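\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\DeclareMathOperator{\Tow}{Tow}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\begin{document}
\title[Sharp Bound State Thresholds]{Sharp Bound State Thresholds for Embedded Singular Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the bound states of a discrete Schr\"odinger operator, on the half-line or the whole line, can approach the essential spectrum when there is an embedded eigenvalue. The fastest rate is a tower of exponentials. For two or more embedded eigenvalues it is doubly exponential, and we give the exact criterion in terms of their number.

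We also show that any doubly exponential rate excludes singular continuous spectrum, and that this threshold is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the theorem that a discrete Schr\"odinger operator with finitely many bound states has no embedded singular spectrum. It is due to Damanik and Killip \cite{dk} on the half-line and to Damanik, Killip, and Simon \cite{dks} on the whole line. We find out how far its hypothesis can be relaxed.

Let $V$ be real with $V(n)\to0$, and let
$$
[h_V\psi](n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)
$$
act either on $\ell^2(\N)$, with $\N=\{1,2,\ldots\}$ and $\psi(0)=0$, or on $\ell^2(\Z)$. We put $\nu=1$ in the first case and $\nu=2$ in the second. By \cite{dhks}, the assumption $V\to0$ just says that $\sigma_{\rm ess}(h_V)=[-2,2]$. Eigenvalues in $[-2,2]$ are called embedded and the others are called bound states. Let $d_1\ge d_2\ge\cdots$ be the distances from the bound states to $[-2,2]$, continued by zeros if there are only finitely many.

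In \cite[Theorem~1]{dks}, an operator is constructed with an embedded eigenvalue and $d_j\le e^{-cj}$. The authors left open whether embedded singular spectrum imposes any lower bound on $d_j$. Remling \cite{rem} improved the example to $d_j\le e^{-cj^2}$, which disproved a conjecture of Simon. He asked for the fastest possible rate and tentatively suggested that it might be $e^{-cj^2}$. We know of no faster example in the literature, and of no lower bound.

There is a lower bound, but it is far smaller than this. Let $\Tow(0)=1$ and $\Tow(j+1)=\exp(\Tow(j))$. By a \emph{rate} we mean a nonincreasing sequence $e_j\in(0,1)$ that tends to zero. An operator \emph{attains} the rate if $d_j\le e_j$ for all large $j$. All our results hold for both values of $\nu$.

\begin{theorem}\label{T:one}
A rate is attained by an operator with an embedded eigenvalue if and only if there is a $C\in\N$ such that
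\begin{equation}\label{E:tower}
e_j\ge\frac1{\Tow(\lceil j/\nu\rceil+C)}\qquad\text{for all }j.
\end{equation}
\end{theorem}

A second embedded eigenvalue changes the answer completely.

\begin{theorem}\label{T:many}
Let $M\ge2$. A rate is attained by an operator with at least $M$ embedded eigenvalues if and only if
\begin{equation}\label{E:sum}
\sum_j\lambda_M^{-j/\nu}\log\frac1{e_j}<\infty,\qquad\text{where}\quad
\lambda_M=\frac{\sqrt M+1}{\sqrt M-1}.
\end{equation}
\end{theorem}

\noindent\textit{Remark.} For example, if $d_j\le\exp(-e^{cj})$ for large $j$, then the number of embedded eigenvalues is less than $\coth^2(\nu c/2)$, and this bound is optimal.

\medskip

Singular continuous spectrum becomes possible just where this bound degenerates.

\begin{theorem}\label{T:sc}
{\rm(a)} If $d_j\le\exp(-e^{cj})$ for some $c>0$ and all large $j$, then $h_V$ has no singular continuous spectrum.

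{\rm(b)} Every rate with $\log\log(1/e_j)=o(j)$ is attained by an operator with nonempty singular continuous spectrum.
\end{theorem}

We obtain the following extension of the results of \cite{dk} and \cite[Theorem~2]{dks} quoted at the outset. By Theorem~\ref{T:one}, it fails for every bounded sequence $C_j$.

\begin{coro}\label{C:ac}
If $d_j\le1/\Tow(\lceil j/\nu\rceil+C_j)$ for large $j$, with integers $C_j\to\infty$, then the spectrum of $h_V$ on $[-2,2]$ is purely absolutely continuous and has multiplicity $\nu$.
\end{coro}

The examples in \cite{dks,rem} increase the coupling of the critical potential $(-1)^n/n$. We keep the critical coupling and instead restart the potential at a sparse sequence of sites $x_j$, where it looks like $(-1)^n/(\ell_j+|n-x_j|)$. A restart costs only one bound state, whatever the values of $x_j$ and $\ell_j$, yet it shrinks the zero-energy solution by a power of $x_j/\ell_j$. The lower bounds show that no bound state can do more.

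We use several ideas from earlier work. The decomposition of $V$ by means of the solutions at energies $\pm2$ comes from \cite{dk}. Damanik and Remling \cite{dr} localized it, in the continuum, and proved that finiteness of the $p$-th eigenvalue moment, $p<1/4$, confines the singular spectral measure to a set of dimension at most $4p$. Almost orthogonality of Pr\"ufer phases goes back to Kiselev, Last, and Simon \cite{kls}. The comparison of scales in the proof of Theorem~\ref{T:sc}(a), and the repeated splitting of eigenvalues in the proof of (b), adapt Kiselev's treatment \cite{kis} of potentials with nearly Coulomb decay. See Liu \cite{liu} for the discrete version of the first argument. For recent work on embedded eigenvalues under pointwise conditions on $V$, see \cite{cll,ll}.

Section~\ref{S:2} contains the examples for Theorems~\ref{T:one} and~\ref{T:many}, and Section~\ref{S:3} the matching lower bounds. Theorem~\ref{T:sc}(a) and the corollary are proved in Section~\ref{S:4}, and Theorem~\ref{T:sc}(b) in Section~\ref{S:5}.

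\section{Embedded Eigenvalues With Rapidly Converging Bound States}\label{S:2}

We first collect some tools that are used throughout. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ for $f\lesssim g\lesssim f$. Let $N(\varepsilon)=\#\{j:d_j\ge\varepsilon\}$. By the min-max principle, $N(\varepsilon)$ is at least the sum of the corresponding counts for the restrictions of $h_V$ to disjoint, non-adjacent intervals. Deleting $r$ sites lowers $N(\varepsilon)$ by at most $2r$. Also, $h_{-V}$ is unitarily equivalent to $-h_V$.

Let $\psi\not\equiv0$ be a real solution of
\begin{equation}\label{E:se}
\psi(n+1)+\psi(n-1)+V(n)\psi(n)=E\psi(n),\qquad n\ge1.
\end{equation}
For $E=2\cos k$ with $0<k<\pi$, the Pr\"ufer variables are
$$
\zeta(n)=e^{ik}\psi(n)-\psi(n-1)=R(n)e^{i\theta(n)},\qquad\chi(n)=\cos(2\theta(n)+k).
$$
Then $R(n)^2\asymp\psi(n)^2+\psi(n-1)^2$, $\Im\zeta(n)=\psi(n)\sin k$, and
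\begin{equation}\label{E:zeta}
\zeta(n+1)=e^{ik}\bigl[\zeta(n)-V(n)\psi(n)\bigr].
\end{equation}
Hence $e^{i\theta(n+1)}=e^{i(\theta(n)+k)}+O(|V(n)|)$, and the increment of $\log R^2$ is $-V\sin2\theta/\sin k+O(V^2)$. If $V(n)=W_n-W_{n-1}+Q(n)$ with $W$ and $Q$ bounded, summation by parts gives
\begin{equation}\label{E:growth}
\log\frac{R(b+1)^2}{R(a)^2}=2\sum_{n=a}^bW_n\chi(n)+O\Bigl(1+\sum_{n=a}^b\bigl(W_n^2+|Q(n)|\bigr)\Bigr).
\end{equation}
Given two solutions, possibly equal, we call $\Phi=2\theta$ and $\Phi=2\theta\pm2\theta'$ \emph{phases}, with frequencies $\omega=2k$ and $\omega=2k\pm2k'$. For any weight $w\ge0$, another summation by parts gives
\begin{equation}\label{E:osc}
|e^{i\omega}-1|\,\Bigl|\sum_{n=a}^bwe^{i\Phi}\Bigr|\lesssim\max_{[a,b]}w+\sum_{n=a}^{b-1}|w(n+1)-w(n)|+\sum_{n=a}^bw|V|.
\end{equation}
These estimates are uniform for $k,k'$ in compact subsets of $(0,\pi)$.

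All our examples are built from \emph{centers} $x_j\in\N$ and \emph{widths} $\ell_j\ge1$ with $\ell_j\to\infty$. Put
\begin{equation}\label{E:rho}
\rho(n)=\min_j\bigl(\ell_j+|n-x_j|\bigr),\qquad D(n)=\max\bigl(\{0\}\cup\{2/\ell_j:x_j=n\}\bigr).
\end{equation}
If $\ell_{j-1}\le\ell_j$ and $x_j\ge4x_{j-1}$, then, with an absolute constant,
\begin{equation}\label{E:gain}
\sum_{x_{j-1}<n\le x_j}\frac1{\rho(n)}\ge2\log\frac{x_j}{\ell_j}-C.
\end{equation}

\begin{lemma}\label{L:hardy}
In each of the following cases there is an $\ell_*$ such that $h_{\pm V}\le2+D$ on $\ell^2(\N)$ whenever all $\ell_j\ge\ell_*$.

{\rm(a)} $W=(\frac12\rho^{-1}-\rho^{-3/2})f$, where $f$ is a fixed real periodic sequence of mean square one, and $V$ equals
$$
V_0(n)=\rho(n)^{-1/2}\bigl[\rho(n+1)^{1/2}W_n-\rho(n-1)^{1/2}W_{n-1}\bigr].
$$

{\rm(b)} $|W|\le1/(8\rho)$ and $V(n)=W_n-W_{n-1}$.
\end{lemma}

\begin{proof}
For $a_n>0$ we have $2|\phi(n)\phi(n+1)|\le a_n|\phi(n)|^2+a_n^{-1}|\phi(n+1)|^2$. So $h_{\pm V}$ is bounded above by multiplication by $a_n+a_{n-1}^{-1}\pm V(n)$. Take
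$$
a_n=\bigl(\rho(n+1)/\rho(n)\bigr)^{1/2}\exp(\xi_n\mp W_n)
$$
with $\xi=O(\rho^{-2})$. This bound is then at most $G(n)+B(n)+O(\rho^{-3})$, where
\begin{align*}
G(n)&=\rho(n)^{-1/2}\bigl[\rho(n+1)^{1/2}+\rho(n-1)^{1/2}\bigr],\\
B(n)&=|V(n)-V_0(n)|+\tfrac12(W_n^2+W_{n-1}^2)+\xi_n-\xi_{n-1}.
\end{align*}
Let $j$ attain the minimum defining $\rho(n)$. If $x_j=n$, then $G(n)\le2+1/\ell_j$. Otherwise,
$$
G\le(1+\rho^{-1})^{1/2}+(1-\rho^{-1})^{1/2}\le2-\tfrac14\rho^{-2}.
$$
It therefore suffices to arrange $B\le\frac14\rho^{-2}-\rho^{-5/2}+O(\rho^{-3})$.

In case (b), $\xi=0$ gives $B\le\frac9{64}\rho^{-2}+O(\rho^{-3})$. In case (a), choose a periodic $f_1$ with $f_1(n)-f_1(n-1)=1-\frac12(f(n)^2+f(n-1)^2)$. Let $\kappa=\frac12\rho^{-1}-\rho^{-3/2}$ and $\xi=\kappa^2f_1$. Then $B=\kappa^2+O(\rho^{-3})$, as required.
\end{proof}

Fix $M\ge1$ and put $q=M+1$, $k_l=\pi l/q$, and $E_l=2\cos k_l$ for $1\le l\le M$. The next lemma lets us meet the boundary condition at all these energies at once. Write $A_E(v)=\bigl(\begin{smallmatrix}E-v&-1\\1&0\end{smallmatrix}\bigr)$.

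\begin{lemma}\label{L:control}
There is an $r_0=r_0(M)$ with the following property. Given nonzero $w_1,\ldots,w_M\in\R^2$, there are $r\le r_0$ and $v_1,\ldots,v_r\in\R$ such that $A_{E_l}(v_r)\cdots A_{E_l}(v_1)\binom10$ is parallel to $w_l$ for every $l$.
\end{lemma}

\begin{proof}
Let $\mathcal G\subset SL_2(\R)^M$ be the semigroup generated by the elements $A(v)=(A_{E_l}(v))_l$. Embed $X=\bigl(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\bigr)$, $Y=X^T$, and $H=[X,Y]$ diagonally, and let $E$ denote multiplication by $E_l$ in the $l$-th factor. Since $A(0)^{2q}=1$ and $A(v)=e^{-vX}A(0)$, the semigroup $\mathcal G$ is a group. It contains the one-parameter groups generated by
$$
X,\qquad A(0)^{-1}XA(0)=-Y,\qquad A(0)XA(0)^{-1}=E^2X-EH-Y.
$$
The Lie algebra generated by these elements contains $H$, then $E^2X$, then $EH$, and then all $E^nX$ and $E^nY$. As the $E_l$ are distinct, it is the full Lie algebra. An arcwise connected subgroup of a Lie group is a Lie subgroup \cite{yam}, so $\mathcal G=SL_2(\R)^M$.

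By Baire's theorem, for some $n$ the compact set of words of length at most $n$ with all $|v_i|\le n$ has an interior point. Finitely many of its translates cover $SO(2)^M$. Thus all elements of $SO(2)^M$ are words of bounded length.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorems~\ref{T:one} and~\ref{T:many}]
First let $\nu=1$. The widths will be nondecreasing with $\ell_j\ge\max(\ell_*,2^j,4/e_{j+2r_0})$, and the centers will obey $x_{j+1}\ge4x_j$. Apply Lemma~\ref{L:hardy}(a) to the real $q$-periodic sequence
$$
f(n)=\eta\sum_{l=1}^Me^{2ik_ln},\qquad\eta=M^{-1/2},
$$
and set $V=V_0+D$. Then $-2\le h_V\le2+2D$, so
\begin{equation}\label{E:dj}
d_j\le4/\ell_j\le e_{j+2r_0}.
\end{equation}

Since $\sum\ell_j^{-1/2}<\infty$, both $\rho^{-3/2}$ and $D$ are summable. Hence $V(n)$ differs from $(f(n)-f(n-1))/(2\rho(n))$ by a summable sequence. For $k=k_l$ and $Z(n)=e^{-ikn}\zeta(n)$, equation \eqref{E:zeta} reads
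$$
Z(n+1)=Z(n)-\frac{V(n)}{2i\sin k}\Bigl(Z(n)-e^{-2ikn}\overline{Z(n)}\Bigr).
$$
Up to errors summable in $a$, the map from $Z(aq)$ to $Z(aq+q)$ is therefore
$$
Z\mapsto Z+b_ae^{-ik}\overline Z,\qquad b_a=\frac{\eta q}{2\rho(aq)}.
$$
In a fixed real basis this is $\mathrm{diag}(1-b_a,1+b_a)$. By the discrete Levinson theorem (see \cite[Section~5]{rem}), a summable perturbation of this system has a nonzero solution of size $O(\prod(1-b_a))$. So at each $E_l$ there is a nonzero solution with
$$
R(n)^2\lesssim\exp\Bigl(-\eta\sum_{m\le n}\rho(m)^{-1}\Bigr).
$$
Put $s_j=\log\ell_j$. We use \eqref{E:gain} up to $x_j$ and $\rho(n)\le\ell_j+n-x_j$ afterwards, and obtain
\begin{equation}\label{E:block}
\sum_{x_j\le n<x_{j+1}}R(n)^2\le C^j\exp\Bigl(\eta\sum_{i\le j}(3s_i-2\log x_i)\Bigr)\sum_{n\le x_{j+1}}n^{-\eta}.
\end{equation}

If $M=1$ and \eqref{E:tower} holds, take $\ell_j=\Tow(j+C')$ with $C'$ large, and $x_j=\lceil\ell_j^3\rceil$. The last sum in \eqref{E:block} is $O(\ell_j)$. So the right-hand side is $O(C^j\ell_j^{-2})$, which is summable.

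If $M\ge2$ and \eqref{E:sum} holds, take $\ell_j=\max(\ell_*,2^j,4/e_{j+2r_0})$ and $x_j=\lceil\exp t_j\rceil$, where
$$
t_j=\lambda^j\Bigl(C'+3\sum_{i\ge j}\lambda^{-i}s_i\Bigr),\qquad\lambda=\lambda_M=\frac{1+\eta}{1-\eta}.
$$
Then $t_{j+1}=\lambda(t_j-3s_j)$. This gives $x_{j+1}\ge4x_j$ if $C'$ is large. Summing the recursion yields
$$
(1-\eta)(t_{j+1}-t_1)=2\eta\sum_{i\le j}t_i-3(1+\eta)\sum_{i\le j}s_i.
$$
So \eqref{E:block} is $O(C^j\exp(-3\sum_{i\le j}s_i))$, which is summable because $s_i\ge i\log2$.

In both cases we have square-summable solutions $\psi_l$ at all the $E_l$. Apply Lemma~\ref{L:control} with $w_l=(\psi_l(1),\psi_l(0))^T$, and place $v_1,\ldots,v_r$ in front of $V$. Every $E_l$ is an eigenvalue of the new operator. The indices of the bound states shift by at most $2r_0$, so by \eqref{E:dj} the rate is attained.

For $\nu=2$, take a half-line operator $h^+$ that attains the rate $(e_{2j+2})$ and extend its potential evenly. On odd sequences the resulting operator $h$ is a copy of $h^+$. Deleting the origin shows that $d_{2j+1}(h)\le d_j(h^+)$. Hence $h$ attains $(e_j)$.
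\end{proof}

\section{Lower Bounds on the Bound States}\label{S:3}

Until the last paragraph of this section we work on the half-line. Constants may depend on $V$ and on the solutions under consideration.

Fix real solutions $u_\pm\not\equiv0$ of \eqref{E:se} with $E=2$ and potentials $\pm V$, choosing them square-summable when possible. Call $n\ge1$ a \emph{node} of $u$ if $u(n)\ne0$ and $u(n)u(n+1)\le0$. By Sturm oscillation theory, if $u_\pm$ has $r$ nodes in $[1,L]$, then the restriction of $h_{\pm V}$ to $[1,L]$ has at least $r-1$ eigenvalues in $[2,\infty)$. (There are exactly $r$ if $u_\pm(0)=0$, and another boundary condition changes the count by at most one.)

List the nodes of both solutions as $z_1\le z_2\le\cdots$. Put $z_0=0$, and $z_j=\infty$ if the list has fewer than $j$ entries. In this section and the next,
\begin{gather*}
\rho(n)=1+\min_{j\ge0}|n-z_j|,\qquad\tau(L)=\sum_{n=1}^L\frac1{\rho(n)},\qquad J(L)=\#\{j\ge0:z_j\le L\},\\
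t_j=\log(3+z_j-z_{j-1}),\qquad T_j=t_1+\cdots+t_j,\qquad T_0=0.
\end{gather*}
On $[1,L]$, the function $\rho$ takes each value at most $2J(L)$ times. Note also that $J\lesssim\tau$, $j\le T_j$, $z_j\le e^{T_j}$, and $\tau(z_j)\lesssim T_j$.

The following is a form of the Damanik--Killip decomposition \cite{dk} that is valid across nodes. The constant $1/4$ is what makes our results sharp.

\begin{prop}\label{P:decomp}
There are bounded real sequences $W,U,Q$ with $V(n)=W_n-W_{n-1}+Q(n)$ and the following properties. With $\Omega(n)=W_n^2+W_{n-1}^2+\rho(n)^{-2}$,
\begin{gather}
V^2+|Q|\lesssim\Omega,\qquad\sum_{n\le L}\Omega(n)\lesssim J(L),\label{E:Q}\\
\sum_{n\le L}\rho(n)(U_n^2+W_n^2)\le\tfrac14\tau(L)+CJ(L),\label{E:quarter}\\
\log\frac{u_\pm(L)^2+u_\pm(L-1)^2}{\rho(L)}=2\sum_{n\le L}(U_n\mp W_n)+O(J(L)).\label{E:edge}
\end{gather}
\end{prop}

\begin{proof}
Call $n$ regular if $\rho(n)\ge5$. The regular sites in $[1,L]$ form at most $J(L)$ intervals, and there are $O(J(L))$ other sites. At the other sites put $W=U=0$.

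For $z_j+2\le n<z_{j+1}$ the ratios $u_\pm(n+1)/u_\pm(n)$ are positive. Write them as $\exp(S_n\mp X_n)$. For $z_j+3\le n<z_{j+1}$, adding and subtracting the equations for $u_\pm$ gives
\begin{align}
2&=e^{S_n}\cosh X_n+e^{-S_{n-1}}\cosh X_{n-1},\label{E:add}\\
V(n)&=e^{S_n}\sinh X_n-e^{-S_{n-1}}\sinh X_{n-1}.\label{E:sub}
\end{align}
By \eqref{E:add}, the positive function $|u_+u_-|^{1/2}$ is concave on $[z_j+2,z_{j+1}]$. Hence $|S_n|\lesssim1/\rho(n)$ for $z_j+3\le n\le z_{j+1}-2$. Let $P_n=e^{S_n}\cosh X_n-1$. Then $e^{S_n}-1\le P_n\le1-e^{-S_{n-1}}$, so $|P_n|+|P_{n+1}|\lesssim1/\rho(n)$ at regular sites. In particular, $X_n$ is bounded there. At these sites define
$$
W_n=\sinh X_n,\qquad U_n=P_n-\frac{\rho'(n)}{2\rho(n)},\qquad\rho'(n)=\rho(n)-\rho(n-1).
$$
The first bound in \eqref{E:Q} follows from \eqref{E:sub} if $n-1$ and $n$ are regular, and is trivial otherwise.

Equation \eqref{E:add} says that $(1+P_n)(1-P_{n+1})=1+W_n^2$, that is,
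$$
P_n^2+W_n^2=(1+P_n)(P_n-P_{n+1}).
$$
Thus $P$ is nonincreasing on any interval $I$ of regular sites. Telescoping gives $\sum_IW^2\lesssim1$, which completes \eqref{E:Q}. Since $\rho P$ is bounded,
$$
\sum_I\rho(P^2+W^2)=\sum_I\rho(n)(P_n-P_{n+1})+O(1)=\sum_I\rho'P+O(1).
$$
Completing the square and using $|\rho'|\le1$ gives \eqref{E:quarter}.

Finally, at regular sites $|u_\pm(n-1)|\lesssim|u_\pm(n)|$ and
$$
S_n\mp X_n=U_n\mp W_n+\tfrac12\log\frac{\rho(n)}{\rho(n-1)}+O(\Omega(n)).
$$
Each remaining site changes the left side of \eqref{E:edge} by $O(1)$, so \eqref{E:edge} follows by summation.
\end{proof}

In particular, the error in \eqref{E:growth} is $O(J(b))$. Moreover, if a phase $\Phi$ has frequency $\omega$ with $|e^{i\omega}-1|\ge\delta$, where $0<\delta\le1$, then
\begin{equation}\label{E:orth}
\Bigl|\sum_{n=a}^b\frac{e^{i\Phi(n)}}{\rho(n)}\Bigr|\lesssim J(b)\log\frac2\delta.
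\end{equation}
Indeed, replacing $1/\rho$ by $w=\min(1/\rho,\delta^2)$ produces an error of this size. For this $w$, the right side of \eqref{E:osc} is $O(\delta J(b))$, by \eqref{E:Q} and the Cauchy--Schwarz inequality.

We need two ways of producing bound states at a definite distance from $[-2,2]$.

\begin{lemma}\label{L:depth}
If $z_j<\infty$, the restriction of $h_V$ to $[1,z_j]$ has at least $j-4$ eigenvalues with $|E|\ge2+e^{-CT_j}$.
\end{lemma}

\begin{proof}
Let $\psi$ solve \eqref{E:se} with $E=2$, and set $y(n)=\psi(n+1)-\psi(n)+W_n\psi(n)$. Then
\begin{align*}
\psi(n)-\psi(n-1)&=y(n-1)-W_{n-1}\psi(n-1),\\
y(n)-y(n-1)&=W_{n-1}\bigl(\psi(n)-\psi(n-1)\bigr)-Q(n)\psi(n).
\end{align*}
It follows that $Y=|\psi|+\rho|y|$ obeys $Y(n)\le(1+C\rho(n)\Omega(n))Y(n-1)$. Put $L=z_j$. By \eqref{E:quarter}, $\sum_{n\le L}\rho\Omega\lesssim T_j$. So the solution $G(\cdot,m)$ with $G(m,m)=0$ and $G(m+1,m)=1$ satisfies $|G(n,m)|\le e^{CT_j}$ for $m\le n\le L$.

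Suppose the restriction $h_L$ has two eigenvalues in $[2,2+\varepsilon]$. Some nonzero combination $\phi$ of the eigenvectors vanishes at $1$. With $f=(h_L-2)\phi$, we have $\phi(n)=\sum_{m<n}G(n,m)f(m)$. Hence $\|\phi\|\le Le^{CT_j}\varepsilon\|\phi\|$. After increasing $C$, we conclude that at most one eigenvalue lies in $[2,2+e^{-CT_j})$. The same holds for $-V$, and oscillation theory finishes the proof.
\end{proof}

For an interval $I$ of $|I|$ sites, let $3I$ be the concentric interval of $3|I|$ sites. The next lemma uses the trial functions of \cite{dhks}.

\begin{lemma}\label{L:loud}
There is a $K>\|V\|_\infty^2$ such that, if $3I\subset\N$ and $|I|\sum_IV^2\ge K$, then the restriction of $h_V$ to $3I$ has an eigenvalue with $|E|\ge2+|I|^{-2}$.
\end{lemma}

\begin{proof}
Let $\phi(n)=\max(0,1-\mathrm{dist}(n,I)/|I|)$ and $\phi_\pm=(1\pm V/4)\phi$. As $h_0-2\ge-4$,
$$
\sum_\pm\langle\phi_\pm|h_{\pm V}-2|\phi_\pm\rangle\ge2\langle\phi|h_0-2|\phi\rangle+\tfrac12\|V\phi\|^2\ge\frac{K/2-4}{|I|}.
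$$
Since $\|\phi_\pm\|^2\lesssim|I|$, any large $K$ will do.
\end{proof}

We call $I$ \emph{quiet} if $|I|\sum_IV^2<K$. In that case $\sum_I|V|\le\sqrt K$.

\begin{prop}\label{P:lower}
Suppose \eqref{E:se} has a nonzero square-summable solution at each of $M$ distinct energies in $[-2,2]$. Then all $d_j$ are positive. With $\nu=1$ and $e_j=d_j$, condition \eqref{E:tower} holds if $M=1$, and \eqref{E:sum} holds if $M\ge2$.
\end{prop}

\begin{proof}
\emph{Step 1: a lower bound on the solutions.} Suppose that $p$ of the energies lie in $(-2,2)$, with Pr\"ufer variables $R_l,\theta_l,\chi_l$, and that $m=M-p$ lie in $\{\pm2\}$. Set $M'=p+2m$. Let $\Lambda(L)$ be the sum of the $p$ numbers $\log R_l(L)^2$ and the $m$ corresponding left sides of \eqref{E:edge}. By \eqref{E:growth} and \eqref{E:edge},
\begin{equation}\label{E:Lambda}
\Lambda(L)=2\sum_{n\le L}\bigl(mU_n+F(n)W_n\bigr)+O(J(L)),\qquad F=f_0+\sum_l\chi_l,
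\end{equation}
where $|f_0|=1$ if $m=1$ and $f_0=0$ otherwise. Thus $m^2+f_0^2=2m$.

Expand $F^2$ and use \eqref{E:orth}. The cross terms contribute $O(J(L))$ to $\sum F^2/\rho$, except for pairs with $k_l+k_{l'}=\pi$. For such a pair we use $2\chi_l\chi_{l'}\le\chi_l^2+\chi_{l'}^2$. Further, $\chi_l^2$ may be replaced by $1/2$ unless $k_l=\pi/2$. In that case $l$ belongs to no pair and we use $\chi_l^2\le1$. So each $l$ contributes at most $1$, and for every interval $I\subset[1,L]$,
$$
\sum_I\frac{m^2+F^2}\rho\le M'\sum_I\frac1\rho+CJ(L).
$$
Combine this with \eqref{E:quarter} and
$$
2|mU+FW|\le2\sqrt{M'}\,\rho(U^2+W^2)+\frac{m^2+F^2}{2\sqrt{M'}\,\rho}.
$$
The result is the case $\ell=1$ of
\begin{equation}\label{E:key}
\Lambda(L)\ge-\sqrt{M'}\,\bigl(\tau(L)-\tfrac12\log\ell\bigr)-CJ(L).
\end{equation}
The inequality also holds for $L>z_j$, with $C$ independent of $j$ and $\ell$, whenever
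\begin{equation}\label{E:quiet}
m=0,\qquad\ell\le z_j-z_{j-1},\qquad I=(z_j-\ell,z_j]\text{ is quiet}.
\end{equation}
Indeed, each $\log R_l$ then changes by $O(1)$ across $I$. So $I$ may be omitted from the sum in \eqref{E:Lambda}, and $\sum_I1/\rho\ge\log\ell$.

\emph{Step 2: the next node.} Let $z_j<\infty$. For $z_j<L\le(z_j+z_{j+1})/2$ we have $\rho(L)=1+L-z_j$, $J(L)=j+1$, and
$$
\tau(L)\le2T_j+\log\rho(L)+C(j+1).
$$

If $M'=1$, then \eqref{E:key} gives $R_1(L)^2\ge e^{-2T_j-C(j+1)}/\rho(L)$. Summing over $L$ shows that $z_{j+1}<\infty$ and $t_{j+1}\le e^{2T_j+C(j+1)}$. Hence $T_{j+1}\le e^{CT_j}$ for $j\ge1$, and so $2CT_{j+1}\le\exp(2CT_j)$ for large $j$. Iterating this and applying Lemma~\ref{L:depth} gives \eqref{E:tower}.

Now let $M'\ge2$, and take an integer $s$ with $1\le s\le(z_{j+1}-z_j)/4$. By square summability, there is an $L\in(z_j+s,z_j+2s]$ at which all $M$ solutions have $\psi(L)^2+\psi(L-1)^2\lesssim1/s$. There $\Lambda(L)\le-M'\log s+C$. Comparing with \eqref{E:key}, we find that $z_{j+1}<\infty$ and
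\begin{equation}\label{E:gap}
(\sqrt{M'}-1)\,t_{j+1}\le2T_j-\tfrac12\log\ell+C(j+1),
\end{equation}
where $\ell=1$ or $\ell$ is as in \eqref{E:quiet}. (If $z_{j+1}-z_j<4$, this is trivial because $\log\ell\le T_j$.) Thus, with $\lambda=\lambda_{M'}$ and a suitable $C_1$, the numbers
$$
D_j=\lambda T_j-T_{j+1}+C_1(j+1),\qquad j\ge0,
$$
are nonnegative, and $D_j\ge c\log\ell$ under \eqref{E:quiet}. In particular $T_j\lesssim\lambda^j$, and Lemma~\ref{L:depth} gives $\log(1/d_j)\lesssim\lambda^j$. If $m\ge1$, then $M'>M$ and this is more than we claimed.

\emph{Step 3: summability.} The remaining case is $m=0$, $M'=M\ge2$. By telescoping, $\sum\lambda^{-j}D_j<\infty$. Therefore $\Delta_j=j+1+\sum_{i\le j}D_i$ also satisfies $\sum\lambda^{-j}\Delta_j<\infty$. It suffices to prove that
\begin{equation}\label{E:defect}
d_{j-4}\ge e^{-C\Delta_j}\qquad(j\ge5).
\end{equation}

Fix $j$ and put $\ell=\lceil\exp(2\Delta_j/c)\rceil$. Let $i_0$ be the largest $i\in[1,j]$ with $z_i-z_{i-1}\le4\ell$, or $i_0=0$ if there is none. If $i_0\ge1$, then
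$$
(\lambda-1)T_{i_0-1}\le t_{i_0}+D_{i_0-1}\lesssim\Delta_j,
$$
so $T_{i_0}\lesssim\Delta_j$. By Lemma~\ref{L:depth}, the interval $[1,z_{i_0}]$ carries at least $i_0-4$ eigenvalues with $|E|\ge2+e^{-C\Delta_j}$.

For $i_0<i\le j$, the interval $I_i=(z_i-\ell,z_i]$ is not quiet, because $c\log\ell>D_i$. By Lemma~\ref{L:loud}, $3I_i$ carries an eigenvalue with $|E|\ge2+\ell^{-2}$. The intervals $[1,z_{i_0}]$ and $3I_i$ are disjoint and non-adjacent, so \eqref{E:defect} follows.
\end{proof}

\begin{proof}[Proof of necessity in Theorems~\ref{T:one} and~\ref{T:many}]
For $\nu=1$ this is immediate from Proposition~\ref{P:lower}. That proposition imposes no boundary condition on the solutions. So for $\nu=2$ it applies to both restrictions $h^\pm$ of $h_V$ to $\pm\N$. Since $d_{2j}(h_V)\ge\min\{d_j(h^+),d_j(h^-)\}$, conditions \eqref{E:tower} and \eqref{E:sum} follow.
\end{proof}

\section{Absence of Singular Continuous Spectrum}\label{S:4}

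We now assume the hypothesis of Theorem~\ref{T:sc}(a). It is inherited by the restriction of $h_V$ to $\N$, to which we apply Section~\ref{S:3}. Lemma~\ref{L:depth} gives $e^{c(j-4)}\lesssim T_j\le j\log(3+z_j)$. Consequently, for $m\ge2$,
\begin{equation}\label{E:few}
J(2^m)\lesssim\log m,\qquad\tau(2^m)\lesssim m+\sum_{z_i\le2^m}\log(3+z_i)\lesssim m\log m.
\end{equation}
Interchanging sums gives $\sum_{2\le m\le X}\tau(2^m)/m^2\lesssim\log X+J(2^X)\lesssim\log X$. Hence
\begin{equation}\label{E:good}
\liminf_{m\to\infty}\tau(2^m)/m<\infty.
\end{equation}

Let $\mu$ be the spectral measure of $h_V$ and $\delta_1$. It suffices to show that $\mu$ has no singular continuous part. Indeed, $\delta_1$ is cyclic on the half-line, and on the whole line the hypothesis is translation invariant. We work on an interval $\mathcal K$ of the form $[0,E_0]$ or $[-E_0,0]$ with $E_0<2$. Let $\mathcal T_E(n)$ be the transfer matrix taking $(\psi(2),\psi(1))$ to $(\psi(n+1),\psi(n))$. The first lemma is in the spirit of \cite{dkl,jl}.

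\begin{lemma}\label{L:mass}
If $0<r\le1$ and $B=\max_{1\le n\le1/r}\|\mathcal T_E(n)\|$, then $\mu([E-r,E+r])\lesssim rB^4$.
\end{lemma}

\begin{proof}
We may assume that $L=\lfloor1/(rB^2)\rfloor\ge1$. Let $z=E+ir$. Variation of constants gives $\|\mathcal T_z(n)^{\pm1}\|\le B(1+rB^2)^L\le eB$ for $n\le L$. The vector $\phi=(h_V-z)^{-1}\delta_1$ solves the homogeneous equation for $n\ge2$, so
$$
|\phi(1)|\ge\Im\phi(1)=r\|\phi\|^2\gtrsim rLB^{-2}|\phi(1)|^2.
$$
Thus $|\phi(1)|\lesssim B^4$. Now use $\mu([E-r,E+r])\le2r\Im\phi(1)$.
\end{proof}

The second lemma plays the role of the dimension bounds in \cite{dk,dr}.

\begin{lemma}\label{L:bounded}
Let $\sigma$ be a measure on $\mathcal K$ with $\sigma([a,b])\lesssim(b-a)^{1/2}$ for all $a<b$. Then $\sup_n\|\mathcal T_E(n)\|<\infty$ for $\sigma$-almost every $E$.
\end{lemma}

\begin{proof}
We may assume $V\not\equiv0$ on $\N$. Single sites are quiet, so the maximal quiet intervals of the form $I=(2^sa,2^s(a+1)]$ partition $\N$. Their dyadic parents are not quiet. Applying Lemma~\ref{L:loud} to every fourth parent of a given length, we see that the number of maximal intervals with $|I|=2^s$ is $O(1+N(4^{-s-1}))=O(1+s)$.

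Cut each $I$ into blocks $B$ of length $2^{\lceil3s/4\rceil}$. By Cauchy--Schwarz,
\begin{equation}\label{E:blocks}
\sum_{B\subset I}\|V\|_{\ell^1(B)}^2\lesssim|I|^{-1/4},\qquad\sum_{B\subset I}|B|^{1/4}\|V\|_{\ell^2(B)}\lesssim|I|^{-3/16}.
\end{equation}
Both bounds are summable over $I$.

Let $F_B(k)=\sum_BV(n)e^{2ikn}$. On $B$, the quantity $e^{i(\theta(n)-kn)}$ is constant up to $O(\|V\|_{\ell^1(B)})$. So for any solution, $\log R$ changes by $O(|F_B(k)|+\|V\|_{\ell^1(B)}^2)$ across $B$, and by $O(1)$ within $B$.

Divide $[0,\pi]$ into $|B|$ equal intervals. Each corresponds to a set of $\sigma$-measure $O(|B|^{-1/2})$. Since $|F_B|^2$ is a trigonometric polynomial of degree at most $2|B|$, Bernstein's inequality in $L^1$ bounds the sum of its maxima on these intervals by $C|B|\int|F_B|^2\,dk$. Hence $\int|F_B|^2\,d\sigma\lesssim|B|^{1/2}\|V\|_{\ell^2(B)}^2$. By \eqref{E:blocks}, $\sum_B|F_B|$ is $\sigma$-integrable, and the lemma follows.
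\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sc}(a)]
Define
$$
H_m=\bigl\{E\in\mathcal K:\mu([E-2^{-m},E+2^{-m}])\ge2^{-m/2}\bigr\}.
$$
For each $m_0$, Lemma~\ref{L:bounded} applies to the restriction of $\mu$ to $\mathcal K\setminus\bigcup_{m\ge m_0}H_m$. By Lemma~\ref{L:mass}, $\mu$ then has finite upper derivative at $\mu$-almost every point of this set. So on $\mathcal K$ the singular part of $\mu$ is carried by $\limsup H_m$. We show that this set is finite, up to a $\mu$-null set.

Let $m$ be large, and let $E_1,\ldots,E_p\in H_m$ have mutual distances at least $\delta=2^{-\sqrt m-1}$. By Lemma~\ref{L:mass}, at each $E_l$ some real solution grows by a factor $\gtrsim2^{m/8}$ within $2^m$ steps. By \eqref{E:growth} and \eqref{E:few}, there are $n_l\le2^m$ with
$$
\sum_{n=2}^{n_l}W_n\chi_l(n)\gtrsim m.
$$
The choice of $\mathcal K$ ensures that $|e^{2i(k_l\pm k_{l'})}-1|\gtrsim\delta$ for $l\ne l'$. Sum over $l$ and use Cauchy--Schwarz, \eqref{E:quarter}, and \eqref{E:orth}:
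$$
p^2m^2\lesssim\tau(2^m)\bigl(p\,\tau(2^m)+p^2J(2^m)\sqrt m\,\bigr).
$$
The second term is $o(p^2m^2)$ by \eqref{E:few}. Therefore $H_m$ is covered by $p_m$ intervals of length $2^{-\sqrt m}$, where
$$
p_m\lesssim\bigl(\tau(2^m)/m\bigr)^2\lesssim(\log m)^2.
$$
By \eqref{E:good}, $\liminf p_m<\infty$. So the set $\liminf H_m$ is finite.

If $l\le\sqrt m$, a covering interval that meets $\mathcal K\setminus H_l$ has $\mu$-measure at most $2^{-l/2}$. Thus $\mu(H_m\setminus H_l)\le p_m2^{-l/2}$, and
$$
\sum_l\sum_{m=l^2}^{l^4}\mu(H_m\setminus H_l)<\infty.
$$
By the Borel--Cantelli lemma, for $\mu$-almost every $E\in\mathcal K$ and all large $l$, the relation $E\notin H_l$ implies $E\notin H_m$ for $l^2\le m\le l^4$. By iteration it implies this for all $m\ge l^2$. Hence $\limsup H_m$ and $\liminf H_m$ differ by a $\mu$-null set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:ac}]
Theorems~\ref{T:one} and~\ref{T:sc}(a) exclude singular spectrum in $[-2,2]$. Lemma~\ref{L:bounded}, applied to Lebesgue measure, shows that on each half-line all solutions are bounded for almost every $E\in(-2,2)$. The energies with this property belong to an essential support of the absolutely continuous spectrum of the half-line operator \cite{sim}. The multiplicity follows because finite-rank perturbations preserve the absolutely continuous part up to unitary equivalence.
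\end{proof}

\section{An Example With Singular Continuous Spectrum}\label{S:5}

By the reflection argument at the end of Section~\ref{S:2}, it is enough to prove Theorem~\ref{T:sc}(b) on the half-line. Throughout this section, $V(n)=W_n-W_{n-1}$ with $|W|\le1$, and all quasimomenta $k_l$ lie in $(\pi/6,\pi/3)$. We write $\psi_l$ for the solution at $2\cos k_l$ with $\psi_l(0)=0$ and $\psi_l(1)=1$. If $\psi_l\in\ell^2$, the spectral measure gives this energy the weight $\|\psi_l\|^{-2}$.

\begin{lemma}\label{L:tail}
Let $W_0,\ldots,W_{n_0-1}$ and $k_1,\ldots,k_p$ be given, with $n_0|k_l-k_{l'}|\ge1$ for $l\ne l'$. Let $\gamma=1+1/(64p)$ and $y_j=\lceil\exp(\gamma^j)\rceil$. Define $\rho$ by \eqref{E:rho} with $\ell_j=n_0y_j$ and $x_j=n_0y_j^2$, and continue $W$ recursively by
$$
W_n=-\frac1{8p\rho(n)}\sum_l\chi_l(n),\qquad n\ge n_0.
$$
Then for $n\ge n_0$, with constants depending only on $p$,
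\begin{equation}\label{E:tail}
\frac{R_l(n)^2}{R_l(n_0)^2}\asymp\exp\Bigl(-\frac1{8p}\sum_{m=n_0}^n\frac1{\rho(m)}\Bigr)\lesssim\Bigl(\frac{n_0}n\Bigr)^2.
\end{equation}
Moreover, let $\varphi$ be a real solution at $2\cos k_l$ with $\psi_l(n)\varphi(n-1)-\psi_l(n-1)\varphi(n)=1$. Then its Pr\"ufer variable satisfies
\begin{equation}\label{E:second}
\frac{\zeta_\varphi(n)}{\zeta_l(n)}=\frac{i\sin k_l+o(1)}{R_l(n)^2}\qquad(n\to\infty).
\end{equation}
\end{lemma}

\begin{proof}
The recursion makes sense because $\chi_l(n)$ depends only on $W_0,\ldots,W_{n-1}$. Since $\sum\rho^{-2}\lesssim1/n_0$, the right side of \eqref{E:osc} with $w=1/\rho$ and $a\ge n_0$ is $O(1/n_0)$. Hence the partial sums of $(\chi_l\chi_{l'}-\frac12\delta_{ll'})/\rho$ are $O(1)$, and \eqref{E:growth} gives the first relation in \eqref{E:tail}. For $x_j\le n<x_{j+1}$, \eqref{E:gain} bounds the sum in \eqref{E:tail} from below by $128p\gamma^{j+1}-Cj$, while $\log(n/n_0)\le2\gamma^{j+1}+C$. This gives the second relation.

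Let $v=\zeta_\varphi/\zeta_l$. The Wronskian condition and \eqref{E:zeta} give $\Im v=R_l^{-2}\sin k_l$ and
$$
v(n+1)-v(n)=-\bigl(V(n)e^{-2i\theta_l(n)}+O(V(n)^2)\bigr)R_l(n)^{-2}.
$$
The series $\sum V\cos2\theta_l$ converges. Indeed, summation by parts reduces it to $\sum W\sin(2\theta_l+k_l)$, in which all frequencies are nonzero, and the tails of this series tend to zero by \eqref{E:osc}. Also $\sum V^2<\infty$. By \eqref{E:tail} and $|V|\lesssim1/\rho$, the sequence $R_l^{-2}$ tends to infinity and has variation $O(R_l(n)^{-2})$ on $[1,n]$. Summation by parts, as in Kronecker's lemma, now gives $\Re v=o(R_l^{-2})$.
\end{proof}

\begin{lemma}\label{L:split}
Let $W$ and $k_1,\ldots,k_p$ be as in Lemma~\ref{L:tail}, and let $\delta>0$. For all large $L$ there are $n_1>L$, $2p$ quasimomenta $k_l^\pm$, and a sequence $\widetilde W$ such that:

{\rm(i)} $\widetilde W=W$ on $[0,L)$, and $|\widetilde W|\le C/n_1$ on $[L,n_1)$ with $C$ independent of $L$;

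{\rm(ii)} on $[n_1,\infty)$, $\widetilde W$ is given by Lemma~\ref{L:tail} for the $k_l^\pm$, with $n_1$ in place of $n_0$;

{\rm(iii)} $k_l^\pm\to k_l$ as $L\to\infty$, and the new eigenfunctions obey
$$
e^{-\delta}\le\frac{\|\psi_l^\pm\|^2}{2\|\psi_l\|^2}\le e^\delta.
$$
\end{lemma}

\begin{proof}
Put
$$
\varepsilon_l=\frac{R_l(L)^2}{2\|\psi_l\|^2\sin^2k_l},\qquad\vartheta_l(n)=\theta_l(L)+k_l(n-L).
$$
By \eqref{E:tail}, $L\varepsilon_l\to0$ and $\varepsilon_l\asymp\varepsilon_1$ as $L\to\infty$. With parameters $\alpha>1$ and $T>1$, set $k_l^\pm=k_l\pm\alpha\varepsilon_l$, $n_1=L+\lceil T/\varepsilon_1\rceil$, and
$$
\widetilde W_n=(\alpha^2+1)\sum_l\varepsilon_l\cos(2\vartheta_l(n)+k_l),\qquad L\le n<n_1.
$$
Then (i) holds. For large $T$ and $L$, the $k_l^\pm$ are $1/n_1$-separated, so we may define the rest of $\widetilde W$ by (ii).

To prove (iii), fix $l$ and drop it from the notation. Let $\beta=\pm\alpha$, and mark by a tilde the quantities belonging to $\widetilde W$ and $\tilde k=k+\beta\varepsilon$. All limits are taken as $L\to\infty$ with $\alpha$ and $T$ fixed. We treat three ranges of $n$.

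First let $n\le L$. Put $t=2\cos\tilde k-2\cos k=-(2+o(1))\beta\varepsilon\sin k$. With $\varphi$ as in Lemma~\ref{L:tail}, write
$$
\binom{\tilde\psi(n)}{\tilde\psi(n-1)}=A_n\binom{\psi(n)}{\psi(n-1)}+tB_n\binom{\varphi(n)}{\varphi(n-1)}.
$$
Then $A_1=1$, $B_1=0$, and for $n<L$,
$$
A_{n+1}-A_n=t\varphi(n)\tilde\psi(n),\qquad B_{n+1}-B_n=-\psi(n)\tilde\psi(n).
$$
By \eqref{E:tail} and \eqref{E:second}, $|\varphi(n)|\lesssim1/R(n)\lesssim1/R(L)$. Hence $\sum_{n\le L}(|t\varphi\psi|+t^2\varphi^2)\lesssim L\varepsilon\to0$. As $\psi\in\ell^2$, Gronwall's inequality shows that $A_n$ and $B_n$ are bounded. It follows that $A_n\to1$ uniformly, $\sum_{n\le L}(\tilde\psi-\psi)^2\to0$, and $B_L\to-\|\psi\|^2$. By \eqref{E:second} and the choice of $\varepsilon$,
\begin{equation}\label{E:start}
\tilde\zeta(L)=\zeta(L)\bigl(1+i\beta+o(1)\bigr).
\end{equation}

Next, for $L\le n\le n_1$, write $\tilde\zeta(n)=R(L)e^{i\vartheta(n)}Z(n)$. Then
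$$
Z(n+1)=e^{i\beta\varepsilon}\Bigl[Z(n)-\frac{\widetilde V(n)}{2i\sin\tilde k}\Bigl(Z(n)-e^{-2i\vartheta(n)}\overline{Z(n)}\Bigr)\Bigr].
$$
The step $n=L$ changes $Z$ by $o(1)$. For $L<n<n_1$ we have
$$
\widetilde V(n)=-2(\alpha^2+1)\sum_{l'}\varepsilon_{l'}\sin k_{l'}\sin2\vartheta_{l'}(n).
$$
So these steps have the form $1+\varepsilon G(n)+O(\varepsilon^2)$, where the real-linear map $G(n)$ is a trigonometric polynomial in $n$ with bounded coefficients and with frequencies independent of $L$. Its mean is
$$
G_0Z=i\beta Z+\tfrac12(\alpha^2+1)\overline Z.
$$
The partial sums $\Gamma(n)=\sum_{L<m<n}(G(m)-G_0)$ are bounded, and the change of variables $1+\varepsilon\Gamma(n)$ replaces $G(n)$ by $G_0$. Thus $Z(n)=e^{xG_0}Z(L)+o(1)$ uniformly, where $x=\varepsilon(n-L)$. Now $1+i\beta$ is an eigenvector of $G_0$ with eigenvalue $(1-\alpha^2)/2$. By \eqref{E:start},
$$
|Z(n)|^2=(1+\alpha^2)e^{-(\alpha^2-1)x}+o(1).
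$$
We have $2\tilde\psi^2\sin^2\tilde k=|\tilde\zeta|^2-\Re\tilde\zeta^2$, and the last term sums to $O(R(L)^2)$ by summation by parts. Therefore
$$
\sum_{L<n<n_1}\tilde\psi(n)^2=\|\psi\|^2\Bigl(\frac{\alpha^2+1}{\alpha^2-1}+O(e^{-cT})\Bigr)+o(1).
$$

Finally, \eqref{E:tail} for the new operator gives
$$
\sum_{n\ge n_1}\tilde\psi(n)^2\lesssim n_1R(L)^2|Z(n_1)|^2\lesssim Te^{-cT}+o(1).
$$
The constants in the last two displays do not depend on $T$ or $L$. Altogether,
$$
\frac{\|\tilde\psi\|^2}{\|\psi\|^2}=\frac{2\alpha^2}{\alpha^2-1}+O(Te^{-cT})+o(1).
$$
Choosing $\alpha$, then $T$, and then $L$ large proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sc}(b)]
At stage $0$, let $W=0$ on $[0,L_0)$ and apply Lemma~\ref{L:tail} with $n_0=L_0$, $p=1$, and $k_1=\pi/4$. At stage $s\ge1$, apply Lemma~\ref{L:split} with $\delta=2^{-s}$ and a large $L=L_s>L_{s-1}$. The operator of stage $s$ has a spectral measure $\mu_s$ and a set $\mathcal E_s$ of $2^s$ eigenvalues, with $\mu_s(\{E\})\asymp2^{-s}$ uniformly in $s$ and $E\in\mathcal E_s$. Let $W$, $V$, and $\mu$ belong to the pointwise limit. We impose two further sets of conditions, each of which only requires $L_s$ to be large.

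The first concerns the bound states. Let $N_e(\varepsilon)=\#\{j:e_j\ge\varepsilon\}$. By hypothesis, $N_e(\varepsilon)/\log\log(1/\varepsilon)\to\infty$ as $\varepsilon\to0$. Assign to stage $s$ the centers and widths from its use of Lemma~\ref{L:tail}. For $s\ge1$, add centers at the multiples of $\ell=\lfloor n_1/(16C)\rfloor$ in $[1,n_1]$, each of width $\ell$, where $C\ge1$ is from Lemma~\ref{L:split}(i). As $L_s\to\infty$, the smallest width of stage $s$ tends to infinity. For $X\ge16$, the number of its widths not exceeding $X$ is at most $C_s\log\log X$, with $C_s$ independent of $L_s$. So for large $L_s$, all these widths exceed $\ell_*$, and for every $\varepsilon>0$ at most $2^{-s-2}N_e(\varepsilon)$ of them are $\le2/\varepsilon$.

Form $\rho$ and $D$ from the centers and widths of all stages. Then $|W|\le1/(8\rho)$, so $V\to0$ and Lemma~\ref{L:hardy}(b) gives
$$
N(\varepsilon)\le2\#\{n:D(n)\ge\varepsilon\}\le N_e(\varepsilon).
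$$
Thus $d_j\le e_j$ for all $j$.

The second set of conditions concerns the measure. After stage $s$, choose disjoint closed intervals $I_E$ centered at the points $E\in\mathcal E_s$, with total length at most $2^{-s}$ and with $\mu_s(I_E)<2\mu_s(\{E\})$. By Lemma~\ref{L:split}(iii), if $L_{s+1}$ is large, the intervals of the next stage can be chosen inside these. All our potentials are bounded by $2$, and any given moments of $\mu$ and $\mu_s$ agree once $L_{s+1}$ is large. By weak convergence we can therefore also ensure, whatever the later choices, that
$$
\tfrac12\mu_s(\{E\})<\mu(I_E)<2\mu_s(\{E\}),\qquad E\in\mathcal E_s.
$$
The set $\bigcap_s\bigcup_{E\in\mathcal E_s}I_E$ then has Lebesgue measure zero and positive $\mu$-measure, and it contains no atom of $\mu$. Hence $\mu$ has a nonzero singular continuous part.
\end{proof}

\end{document}
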